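# List decoding on product sets with no loss in the number of variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Venkitesh showed that $m$-variate folded Reed–Muller codes of designed distance $\delta$ can be list decoded up to radius $\delta-\varepsilon$ with folding parameter $O(m^2/\varepsilon^{2m})$. We show that folding parameter $1/\varepsilon^2$ suffices for every $m$, and that the list has at most $1/\varepsilon$ elements. The decoder is deterministic and runs in polynomial time, with an exponent independent of $m$ and $\varepsilon$. The same holds for multivariate multiplicity codes in large characteristic. We also list decode Reed–Muller and multiplicity codes on arbitrary product sets up to the Johnson radius, over every finite field.

## 1. Introduction

### 1.1 The codes

Let $\mathbb F$ be a field, and let $m,s\ge1$, $n\ge2$ and $1\le k\le sn$. Let $\mathcal A=A_1\times\dots\times A_m$, where each $A_i\subseteq\mathbb F$ has $n$ elements. A *message* is a polynomial $f\in\mathbb F[X_1,\dots,X_m]$ of total degree less than $k$. Its encoding has one block
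$$\mathrm{Enc}(f)_a=(f[a,\nu])_{\nu\in\mathbb N^m,\ |\nu|<s}$$
for each $a\in\mathcal A$. We consider two families.

* **Folded Reed–Muller codes.** Here $f[a,\nu]=f(Q^{\nu_1}a_1,\dots,Q^{\nu_m}a_m)$. The element $Q\in\mathbb F^\times$ has order at least $k$, and for each $i$ the $sn$ points $Q^ja$ ($a\in A_i$, $0\le j<s$) are distinct.
* **Multiplicity codes.** Here $f[a,\nu]$ is the Hasse derivative $f^{(\nu)}(a)$. We put $Q=1$ in this case. Taking $s=1$ gives Reed–Muller codes.

The distance between two words is the fraction of blocks on which they differ. Put
$$N=n^m\binom{m+s-1}{m},\qquad R=\frac{k-1}{sn},\qquad \delta=1-R.$$
A word has $N$ field entries, and $\delta$ is the designed distance. Division of exponents by $n$ shows that there are at most $N$ monomials of degree less than $k$.

The codes of Venkitesh [V] are the folded case with $\mathbb F=\mathbb F_{q^3}$, $Q$ primitive, $A_i=A\subseteq\mathbb F_q^\times$ and $s\le q$. His "$Q$-multiplicity codes" differ from these only by an explicit invertible linear map on each block, so our results for folded codes apply to them.

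### 1.2 Best previous results

**Decoding up to radius $\delta-\varepsilon$.** The main theorem of [V] decodes folded Reed–Muller codes with $s=O(m^2/\varepsilon^{2m})$. It states that the list lies in an affine space of dimension $O(m^2/\varepsilon)$. That paper also remarks, without a statement or proof, that univariate methods give further list-size bounds.

For multiplicity codes in characteristic $0$ or at least $k$, Bhandari, Harsha, Kumar and Sudan [BHKSu] require $s\ge s_0(m,\varepsilon)$. They bound the list size by $\exp(O(\frac{m^2}{\varepsilon}\log^2\frac1\varepsilon))$, using a randomized pruning step. To our knowledge these are the best results for general product sets.

**One variable.** For $m=1$, Chen and Zhang [CZ] proved the list-size bound of Theorem 1 below. Ashvinkumar, Habib and Srivastava [AHS] gave a randomized decoder with running time $\mathrm{poly}(1/\varepsilon)\tilde O(n)$, and a deterministic one with running time $(1/\varepsilon)^{O(2^{1/\varepsilon})}\tilde O(n)$. They asked for a deterministic decoder that is polynomial in both $n$ and $1/\varepsilon$. The recent decoders for Reed–Solomon codes at capacity [BCPZZ, J] concern one variable and large characteristic, and give polynomial-size lists.

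**Small $s$.** Reed–Muller codes [KK] and multiplicity codes [BHKSh] on product sets can be decoded up to radius $\delta/2$. Decoding up to the Johnson radius $1-\sqrt R$ was known for $\mathcal A=\mathbb F_q^m$ [PW, Ko]. For general product sets it was open, even for $s=1$; see [KK, BHKSu, V].

### 1.3 New results

**Theorem 1.** *Consider a folded Reed–Muller code over any field, or a multiplicity code in characteristic $0$ or at least $k$. Let $1\le L\le s$ be an integer such that*
$$\rho:=\frac{k-1}{(s-L+1)n}<1.$$
*For every received word $w$, at most $L$ messages have encodings at distance less than*
$$\frac{L}{L+1}(1-\rho)$$
*from $w$. A deterministic algorithm finds them in $N^{O(1)}$ steps, counting a field operation as one step. The exponent is an absolute constant.*

**Corollary 2.** *For these codes, let $0<\varepsilon<\delta$ and $s\ge1/\varepsilon^2$. For every $m$, the list at radius $\delta-\varepsilon$ has at most $1/\varepsilon$ elements and can be found deterministically in $N^{O(1)}$ steps.*

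*Proof.* Take $L=\lfloor1/\varepsilon\rfloor$. Then $\frac{L-1}{s-L+1}<\varepsilon$, so $1-\rho\ge\delta-R\varepsilon>0$. Also $\frac L{L+1}>1-\varepsilon$. The radius in Theorem 1 therefore exceeds $(1-\varepsilon)(\delta-R\varepsilon)\ge\delta-\varepsilon$. ∎

Thus neither the folding parameter nor the list size depends on $m$. The case $m=1$ answers the question of [AHS].

For fixed $\delta$ and $n\ge1/\varepsilon$, the list size is optimal up to a constant factor. To see this, take
$$g=\prod_{a\in A'}\prod_{j<s}(X_1-Q^ja),\qquad A'\subseteq A_1,\quad |A'|=\lfloor(k-1)/s\rfloor.$$
Its encoding is nonzero on at most a fraction $\delta+1/n$ of the blocks. Divide these blocks evenly among $t\le n$ distinct scalar multiples of $g$. This gives a word within distance $\delta-\delta/t+2/n$ of all $t$ of them. So lists of size $\lfloor\delta/(\varepsilon+2/n)\rfloor$ occur.

Our second theorem settles the problem for the Johnson radius.

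**Theorem 3.** *Consider a multiplicity code over any finite field $\mathbb F_q$, with any $m,s\ge1$ and any product set $\mathcal A$ as above. All messages whose encodings are at distance less than $1-\sqrt R$ from a received word can be found in expected time $(N\log q)^{O(1)}$, or deterministically in time $(Nq)^{O(1)}$. The exponents are absolute constants.*

### 1.4 Method

Interpolating in all $m$ variables at once takes an $m$-th root in the parameter count. This causes the factor $\varepsilon^{-2m}$ in [V]. We instead eliminate one variable at a time and record what is learned as a weighted flag of subspaces. The total weight is controlled without any error term (Section 3). This lets us confine the list to an affine space of dimension at most $L-1$ (Section 4). Section 5 extracts the list by linear algebra. Section 6 proves Theorem 3 independently, by passing an irreducible curve through all points of $\mathcal A$.

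Recovering leading coefficients first follows Kim and Kopparty [KK]. Interpolants that are linear in shifts or derivatives come from Guruswami and Wang [GW]. Lemma 7 extends the subspace-design theorem of Guruswami and Kopparty [GK] to several variables. Section 6 uses Guruswami–Sudan interpolation [GS] and Roth–Ruckenstein root finding [RR].

All expectations below are over uniform distributions.

## 2. Weights

A *weight* on a finite-dimensional vector space $Z$ is a function $u:Z\to\mathbb Q\cup\{\infty\}$ that is infinite exactly at $0$ and for which every set $\{u>\tau\}$ is a subspace.

A basis compatible with this flag of subspaces is called *adapted*. It satisfies
$$u\Big(\sum c_jv_j\Big)=\min\{u(v_j):c_j\ne0\}.$$
Algorithms store a weight by its values on an adapted basis. For such a basis, define
$$\operatorname{mass}(u)=\sum_j u(v_j)=\int_0^\infty\dim\{u>\tau\}\,d\tau-\int_{-\infty}^0\operatorname{codim}\{u>\tau\}\,d\tau.\tag{1}$$
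At most $\dim\{u>\tau\}$ vectors of any basis have weight greater than $\tau$. Hence
$$\sum_j u(v_j)\le\operatorname{mass}(u)\quad\text{for every basis }(v_j).\tag{2}$$

**Lemma 4 (merging).** *Given weights $u_1,\dots,u_t$ on $Z$, one can compute in polynomial time a weight $u\ge\sum u_j$ with $\operatorname{mass}(u)=\sum\operatorname{mass}(u_j)$.*

*Proof.* It suffices to treat $t=2$. Any two flags have a common adapted basis, which Gaussian elimination finds (the Bruhat decomposition). Define $u=u_1+u_2$ on this basis and declare the basis adapted to $u$. The masses add. The inequality holds because a minimum of sums is at least the sum of the minima. ∎

## 3. The transfer theorem

Fix $1\le\sigma\le s$ and finite-dimensional spaces $\Lambda,V$.

Let $J_i$ be the space of arrays $z=(z_\nu)$ with entries in $V$, indexed by $\nu\in\mathbb N^i$ with $|\nu|<\sigma$. In particular, $J_0=V$. For a polynomial $G$ in $i$ variables with coefficients in $V$, write
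$$\operatorname{jet}_aG=(G[a,\nu])_{|\nu|<\sigma}\in J_i.$$
Let $\preceq$ be the lexicographic order on exponents, with $X_1$ most significant. Write $G_d$ for the coefficient of $X^d$ in $G$.

**Theorem 5 (transfer).** *Given $e\in\mathbb N^m$ and subspaces $U_a\subseteq\Lambda\oplus J_m$ for $a\in\mathcal A$, one can compute a weight $u$ on $\Lambda\oplus V$ with the following properties.*

1. *$u\ge0$ on $0\oplus V$.*
2. *$\operatorname{mass}(u)\le\sigma\,\mathbb E_a\dim U_a-|e|\dim\Lambda/n$.*
3. *Let $\lambda\in\Lambda$ and $d\in\mathbb N^m$. Let $G\in V[X_1,\dots,X_m]$ have all exponents $\preceq d$. If $\lambda=0$ or $d\succeq e$, then*
$$\sigma\Pr_a[(\lambda,\operatorname{jet}_aG)\in U_a]\le\frac{|d|}{n}+u(\mathbf 1_{d=e}\lambda,\,G_d).$$

*The computation is deterministic and polynomial in $N$, $|e|$, $\dim\Lambda$ and $\dim V$.*

The same weight $u$ works for all $d$. This will be essential in Section 4.

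### 3.1 Eliminating one variable

For $z\in J_i$, let $\operatorname{ord}z=\min\{|\nu|:z_\nu\ne0\}$, with $\operatorname{ord}0=\infty$. Put
$$J_i^{>h}=\{z:\operatorname{ord}z>h\},\qquad 
\kappa_i=\sum_{h=0}^{\sigma-1}\dim J_i^{>h}=\dim V\sum_{\nu\in\mathbb N^i,\,|\nu|<\sigma}|\nu|.$$
A weight $\omega$ on $\Lambda\oplus J_i$ is *regular* if $\omega(0,z)\ge\operatorname{ord}z$ for all $z$.

For $c\in\mathbb F^\times$, put $z^{[c]}=(c^{|\nu|}z_\nu)_\nu$. For a univariate polynomial $g=(g_\nu)\in J_{i-1}[X]$, let $\operatorname{jet}_ag\in J_i$ be the array with entry $g_\nu[a,j]$ at the index $(j,\nu)$.

**Lemma 6.** *Let $A$ be one of $A_1,\dots,A_m$, and let $e\ge0$ and $B\ge1$ be integers. For $a\in A$, let $\omega_a$ be a regular weight on $\Lambda\oplus J_i$ with finite values in $\frac1B\mathbb Z$. One can compute a regular weight $\omega'$ on $\Lambda\oplus J_{i-1}$, with finite values in $\frac1{nB}\mathbb Z$, such that:*

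*(a) $\operatorname{mass}(\omega')-\kappa_{i-1}\le\mathbb E_a\operatorname{mass}(\omega_a)-\kappa_i-e\dim\Lambda/n$.*

*(b) Let $d\ge0$, and let $g\in J_{i-1}[X]$ have degree at most $d$ and $X^d$-coefficient $\bar g$. Let $\lambda\in\Lambda$, and let $c$ be an integer power of $Q$. Suppose that either $\lambda=0$, or $d\ge e$ and $c=1$. Then*
$$\mathbb E_a\min\{\sigma,\ \omega_a(\lambda,(\operatorname{jet}_ag)^{[c]})\}\le\frac dn+\min\{\sigma,\ \omega'(\mathbf 1_{d=e}\lambda,\ \bar g^{[Q^{e-d}]})\}.$$

*Proof.* Write $Z=\Lambda\oplus J_{i-1}$. In Steps 1–3, fix $\xi\in\{0,\frac1B,\dots,\frac{B-1}B\}$.

**Step 1: interpolation.** An *interpolant* $\Psi$ consists of a polynomial $\Psi_*\in\Lambda^*[X]$ and polynomials $\Psi_\nu\in V^*[X]$ for $\nu\in\mathbb N^{i-1}$, $|\nu|<\sigma$.

For $a\in A$, $0\le h<\sigma$ and $(\lambda,z)\in\Lambda\oplus J_i$, define
$$\beta_{a,h}(\Psi;\lambda,z)=\Psi_*[a,h]\lambda+
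\begin{cases}
\displaystyle\sum_{|\nu|\le h}\Psi_\nu[a,h]\,z_{(h-|\nu|,\nu)}&\text{(folded)},\\[2ex]
\displaystyle\sum_{j+|\nu|\le h}\Psi_\nu[a,h-j]\,z_{(j,\nu)}&\text{(multiplicity)}.
\end{cases}$$
Call $\Psi$ a *solution* if, for all $a\in A$ and $0\le h<\sigma$:

* (I) $\Psi_\nu[a,h]=0$ whenever $h<|\nu|$;
* (II) $\beta_{a,h}(\Psi;\cdot)$ vanishes on $\{\omega_a>h+\xi\}$.

Condition (I) consists of $n\kappa_{i-1}$ linear equations. The form $\beta_{a,h}(\Psi;\cdot)$ always vanishes on $0\oplus J_i^{>h}$. By regularity, this space lies in $\{\omega_a>h+\xi\}$. So the solutions are defined by at most
$$M_\xi=n(\kappa_{i-1}-\kappa_i)+\sum_{a\in A}\sum_{h=0}^{\sigma-1}\dim\{\omega_a>h+\xi\}\tag{3}$$
homogeneous linear equations.

**Step 2: a weight from top coefficients.** The *height* of $\Psi$ is $\max\{\deg\Psi_*-e,\ \max_\nu\deg\Psi_\nu\}$. If the height is at most $D$, where $D\ge-e$, let $\operatorname{top}_D\Psi\in Z^*$ consist of the coefficient of $X^{D+e}$ in $\Psi_*$ and the coefficients of $X^D$ in the $\Psi_\nu$.

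Let $\Phi_D$ be the space of all $\operatorname{top}_D\Psi$ for solutions of height at most $D$. With $M=M_\xi$, the solutions of height at most $M$ form a space of dimension
$$\sum_{D=-e}^M\dim\Phi_D\ \ge\ e\dim\Lambda+(M+1)\dim Z-M.$$
Equivalently,
$$\sum_{D=0}^M\operatorname{codim}\Phi_D-\sum_{D=-e}^{-1}\dim\Phi_D\le M-e\dim\Lambda.\tag{4}$$
For $D<0$ we have $\dim\Phi_D\le\dim\Lambda$. The first sum in (4) is therefore at most $M$, so $\Phi_D=Z^*$ for some $D\le M$.

For $v\ne0$, let $u_\xi(v)$ be the least $D$ such that $\Phi_D$ does not annihilate $v$. This defines a weight with $\{u_\xi>D\}=\bigcap_{D'\le D}\Phi_{D'}^\perp$. By (1) and (4),
$$\operatorname{mass}(u_\xi)\le M_\xi-e\dim\Lambda.\tag{5}$$

**Step 3: counting zeros.** Take $\lambda,g,d,c$ as in (b), and put
$$z_a=(\operatorname{jet}_ag)^{[c]},\qquad t_a=\omega_a(\lambda,z_a),\qquad v=(\mathbf 1_{d=e}\lambda,\ \bar g^{[Q^{-d}]}).$$
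We claim that
$$\#\{(a,h):0\le h<\sigma,\ t_a>h+\xi\}\le d+u_\xi(v).\tag{6}$$
This is trivial if $v=0$. Otherwise let $D=u_\xi(v)$, and choose a solution $\Psi$ of height at most $D$ with $(\operatorname{top}_D\Psi)(v)\ne0$. Consider the scalar polynomial
$$E(X)=\Psi_*(X)\lambda+\sum_\nu\Psi_\nu(X)\,g_\nu(Q^{-|\nu|}X).$$
Since $\lambda=0$ or $d\ge e$, its degree is at most $D+d$. Its coefficient of $X^{D+d}$ is $(\operatorname{top}_D\Psi)(v)$. So $E\ne0$.

In the folded case, (I) gives
$$E(Q^ha)=\Psi_*(Q^ha)\lambda+\sum_{|\nu|\le h}\Psi_\nu(Q^ha)\,g_\nu(Q^{h-|\nu|}a).$$
As $\lambda=0$ or $c=1$, it follows that $\beta_{a,h}(\Psi;\lambda,z_a)=c^hE[a,h]$. In the multiplicity case $c=Q=1$, and the same identity follows from (I) and the Leibniz rule.

By (II), $E[a,h]=0$ for every pair counted in (6). In the folded case these pairs give distinct roots. In the multiplicity case the relevant values of $h$ form an initial segment for each $a$, so they count roots with multiplicity. This proves (6).

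**Step 4: combining the weights.** We first account for negative values of $\omega_a$. For $\tau<0$, regularity shows that $\{\omega_a>\tau\}=\Lambda_{a,\tau}\oplus J_i$ for some subspace $\Lambda_{a,\tau}$. Hence
$$b_a(\lambda,z)=\min\{0,\omega_a(\lambda,0)\}\qquad\text{for }(\lambda,z)\ne0$$
defines a weight on $Z$, and
$$\operatorname{mass}(b_a)=-\int_{-\infty}^0\operatorname{codim}\{\omega_a>\tau\}\,d\tau.$$
The $\Lambda$-component of $v$ is $\lambda$ or $0$, so $\min\{0,t_a\}\le b_a(v)$.

Use Lemma 4 to merge all the weights $u_\xi/(nB)$ and $b_a/n$ into one weight $u$. Define
$$\omega'(\lambda,z)=u(\lambda,z^{[Q^{-e}]}).$$
This construction uses only $e$ and the $\omega_a$. The finite values of $\omega'$ lie in $\frac1{nB}\mathbb Z$. Averaging (3) and (5) over $\xi$ gives
$$\operatorname{mass}(\omega')\le\kappa_{i-1}-\kappa_i-\frac{e\dim\Lambda}{n}+\mathbb E_a\Big[\int_0^\sigma\dim\{\omega_a>\tau\}\,d\tau+\operatorname{mass}(b_a)\Big].$$
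By (1), the bracket is at most $\operatorname{mass}(\omega_a)$. This proves (a).

The average over $\xi$ of the left side of (6) is $\sum_a\min\{\sigma,\max\{0,t_a\}\}$. Add $\sum_a\min\{0,t_a\}$ and divide by $n$ to get
$$\mathbb E_a\min\{\sigma,t_a\}\le\frac dn+u(v)=\frac dn+\omega'(\mathbf 1_{d=e}\lambda,\ \bar g^{[Q^{e-d}]}).$$
The left side is also at most $\sigma$. This proves (b).

Finally, let $0\ne z\in J_{i-1}$. Apply (b) with $\lambda=0$, $d=0$, $c=1$ and the constant polynomial $g=z^{[Q^{-e}]}$. Every jet of $g$ has order at least $\operatorname{ord}z$, and $\operatorname{ord}z<\sigma$. Thus $\omega'(0,z)\ge\operatorname{ord}z$, so $\omega'$ is regular. ∎

### 3.2 Proof of Theorem 5

For $a\in\mathcal A$, let $\omega_a$ be the weight with finite values in $\{0,\dots,\sigma\}$ such that
$$\{\omega_a>h\}=U_a+(0\oplus J_m^{>h})\qquad(0\le h<\sigma).$$
It is regular, it is at least $\sigma$ on $U_a$, and $\operatorname{mass}(\omega_a)-\kappa_m\le\sigma\dim U_a$.

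For $j=1,\dots,m$ in turn, apply Lemma 6 with $A=A_j$ and parameter $e_j$, separately for each $(a_{j+1},\dots,a_m)$. After round $j$ we have a regular weight $\omega^j_a$ on $\Lambda\oplus J_{m-j}$ for every $a\in A_{j+1}\times\dots\times A_m$. Let $u$ be the single weight left after round $m$. Property 1 is its regularity. Property 2 follows by summing (a) over the rounds, since $\kappa_0=0$.

For property 3, let $G^j\in V[X_{j+1},\dots,X_m]$ be the coefficient of $X_1^{d_1}\cdots X_j^{d_j}$ in $G$. Its degree in $X_{j+1}$ is at most $d_{j+1}$.

Put $\lambda^j=\lambda$ if $(d_1,\dots,d_j)=(e_1,\dots,e_j)$, and $\lambda^j=0$ otherwise. Put $c_0=1$, and $c_j=Q^{e_j-d_j}$ for $j\ge1$. With $\omega^0_a=\omega_a$, define
$$y_j=\mathbb E_a\min\{\sigma,\ \omega^j_a(\lambda^j,(\operatorname{jet}_aG^j)^{[c_j]})\}.$$
If $j<m$ and $\lambda^j\ne0$, then $c_j=1$ and $d_{j+1}\ge e_{j+1}$. So (b) applies to the polynomial in $X_{j+1}$ obtained by taking jets of $G^j$ in the later variables. Averaging over $(a_{j+2},\dots,a_m)$ gives $y_j\le d_{j+1}/n+y_{j+1}$.

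Now $y_0\ge\sigma\Pr_a[(\lambda,\operatorname{jet}_aG)\in U_a]$ and $y_m\le u(\mathbf 1_{d=e}\lambda,G_d)$. This proves property 3.

There are at most $n^m$ calls to Lemma 6. In each, $B\le n^m$ and $M_\xi\le2n\sigma\dim(\Lambda\oplus J_m)$. All finite values of the output weights lie between $-|e|/n$ and this bound on $M_\xi$. Each call therefore consists of polynomially many Gaussian eliminations of polynomial size. ∎

## 4. A small affine space containing the list

Assume the hypotheses of Theorem 1. Set $\sigma=s-L+1$, so that $(k-1)/n=\sigma\rho$. Let $V$ have one coordinate for each $\gamma\in\mathbb N^m$ with $|\gamma|<L$. Define $Tf=(T_\gamma f)_\gamma\in V[X_1,\dots,X_m]$ by
$$T_\gamma f=f(Q^{\gamma_1}X_1,\dots,Q^{\gamma_m}X_m)\quad\text{(folded)},\qquad T_\gamma f=X^\gamma f^{(\gamma)}\quad\text{(multiplicity)}.$$
We use two facts.

**(T1)** *There are explicit linear maps $\theta_a$ with $\operatorname{jet}_aTf=\theta_a(\mathrm{Enc}(f)_a)$.*

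This holds because $(L-1)+(\sigma-1)=s-1$. In the multiplicity case, use the Leibniz rule.

**(T2)** *We have $TX^d=\chi_dX^d$ for vectors $\chi_d\in V$. For any set of at most $L$ exponents $d$ with $|d|<k$, these vectors are linearly independent.*

In the folded case, the coordinates of $\chi_d$ are the monomials of degree less than $L$ evaluated at $(Q^{d_1},\dots,Q^{d_m})$. In the multiplicity case, they are $\prod_i\binom{d_i}{\gamma_i}$. Integer combinations of these give all monomials of degree less than $L$ evaluated at $d\in\mathbb F^m$.

In either case, our hypotheses make the evaluation points distinct. Given at most $L$ distinct points, a product of at most $L-1$ affine forms vanishes at all but any chosen one. This proves (T2).

**Lemma 7.** *Let $W$ be a space of messages of dimension $r\le L$, and let $W_a=\{f\in W:\mathrm{Enc}(f)_a=0\}$. Then $\mathbb E_a\dim W_a\le\rho r$. In particular, $\mathrm{Enc}$ is injective.*

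*Proof.* Apply Theorem 5 with $\Lambda=0$, $e=0$ and $U_a=\operatorname{jet}_a(TW)$. By (T1), $\dim U_a\le r-\dim W_a$.

Choose a monic basis of $W$ with distinct leading exponents $d^1,\dots,d^r$. Property 3 gives $u(\chi_{d^j})\ge\sigma(1-\rho)$. By (T2), these vectors extend to a basis of $V$. Since $u\ge0$, inequality (2) and property 2 give
$$r\sigma(1-\rho)\le\operatorname{mass}(u)\le\sigma(r-\mathbb E_a\dim W_a).\qquad∎$$

Let $\alpha$ be the least multiple of $n^{-m}$ with
$$\alpha>\frac{1+L\rho}{L+1}.\tag{7}$$
Call a message *close* if its encoding agrees with $w$ on at least a fraction $\alpha$ of the blocks. These are exactly the messages in Theorem 1.

**Proposition 8.** *In $N^{O(1)}$ deterministic steps, one can either find an affine space of messages of dimension at most $L-1$ containing all close messages, or determine that there are none.*

*Proof.* Process the exponents $e$ with $|e|<k$ in decreasing lexicographic order. Write $f_{\succ e}$ for the part of $f$ with exponents $\succ e$.

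Before processing $e$, we have an affine space $H$ of messages supported on exponents $\succ e$. It has dimension at most $L-1$ and contains $f_{\succ e}$ for every close $f$. Initially $H=\{0\}$.

If $\dim H<L-1$, replace $H$ by $H+\mathbb FX^e$. Otherwise write
$$H=P_0+\operatorname{span}(P_1,\dots,P_{L-1}),$$
where $P_1,\dots,P_{L-1}$ are monic with distinct leading exponents $d^j\succ e$.

Let $\Lambda=\mathbb F^L$, with standard basis $\mathbf b_0,\dots,\mathbf b_{L-1}$. Let $U_a$ be spanned by the $L$ vectors
$$(\mathbf b_0,\ \theta_a(w_a)-\operatorname{jet}_aTP_0),\qquad(\mathbf b_j,\ -\operatorname{jet}_aTP_j)\quad(1\le j<L).$$
Theorem 5 gives a weight $u$ with
$$\operatorname{mass}(u)\le L(\sigma-|e|/n).\tag{8}$$
Apply property 3 to $\lambda=\mathbf b_j$, $G=-TP_j$ and $d=d^j$. The probability there is $1$, so
$$u(0,\chi_{d^j})\ge\sigma-|d^j|/n.\tag{9}$$

Now let $f$ be close. Write $f_{\succ e}=P_0+\sum_{j\ge1}\lambda_jP_j$, and put $\lambda=(1,\lambda_1,\dots,\lambda_{L-1})$. At every block where $\mathrm{Enc}(f)$ agrees with $w$, we have $(\lambda,\operatorname{jet}_aT(f-f_{\succ e}))\in U_a$. Property 3 with $d=e$ shows that $(\lambda,f_e\chi_e)$ lies in the subspace
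$$S'=\{v\in S:u(v)\ge\sigma\alpha-|e|/n\},\qquad\text{where }S=\Lambda\oplus\mathbb F\chi_e.$$

We claim that $S'\ne S$. Otherwise, take a basis of $S$, which has $L+1$ elements, together with the vectors $(0,\chi_{d^j})$. These are independent by (T2). Complete them to a basis of $\Lambda\oplus V$ using vectors of $0\oplus V$, which have nonnegative weight. By (2), (8) and (9),
$$(L+1)\Big(\sigma\alpha-\frac{|e|}n\Big)+\sum_{j=1}^{L-1}\Big(\sigma-\frac{|d^j|}n\Big)\le L\Big(\sigma-\frac{|e|}n\Big).$$
Rearranging gives
$$(L+1)\sigma\alpha\le\sigma+\frac{|e|+\sum_j|d^j|}{n}\le\sigma(1+L\rho),$$
contrary to (7).

Thus $\dim S'\le L$. Replace $H$ by
$$\Big\{P_0+\sum_{j\ge1}\lambda_jP_j+cX^e:\ (\lambda,c\chi_e)\in S',\ \lambda_0=1\Big\}.$$
This set contains $f_{\succ e}+f_eX^e$ for every close $f$. If it is empty, stop. Otherwise it is an affine space of dimension at most $L-1$. There are at most $N$ rounds, each of polynomial cost. ∎

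## 5. Deterministic pruning

The next statement does not involve polynomials. Words have $N$ entries, partitioned into blocks indexed by $a$.

**Proposition 9.** *Let $\rho<1$, and let $\alpha$ satisfy (7). Let $H=c_0+W$ be an affine space of words such that*
$$\mathbb E_a\dim\{g\in S:g_a=0\}\le\rho\dim S\quad\text{for every subspace }S\subseteq W.$$
*Then at most $L$ words of $H$ agree with a given word $w$ on at least a fraction $\alpha$ of the blocks. They can be found in $(NL)^{O(1)}$ deterministic steps.*

*Proof.* Call the desired words *close*. We will find their exact sets of agreement with $w$, one entry at a time.

**Systems.** A *system* is a vector space $Z$ with a linear form $\varphi$ and a subspace $K_a$ for each block. It is *tame* if
$$\mathbb E_a\dim(S\cap K_a)\le\rho\dim S\quad\text{for every subspace }S\subseteq\ker\varphi.$$
Restricting a system to a subspace preserves tameness.

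A vector is *heavy* if it lies in at least a fraction $\alpha$ of the $K_a$. A subspace $S$ is *dense* if $\mathbb E_a\dim(S\cap K_a)\ge\alpha\dim S$. A direct sum of dense subspaces is dense. We need two further facts.

*(i) In a tame system, every dense subspace has dimension at most $L$.*

Since $S\cap\ker\varphi$ has codimension at most one in $S$, tameness gives $\mathbb E_a\dim(S\cap K_a)\le\rho\dim S+1-\rho$. If $S$ is dense, then $\dim S\le\frac{1-\rho}{\alpha-\rho}<L+1$ by (7).

*(ii) Any subspace $S$ can be shrunk in polynomial time to a dense subspace, possibly zero, containing all its heavy vectors.*

Suppose $S$ is not dense. For each $a$, give a nonzero vector of $S$ weight $1$ if it is in $K_a$, and weight $0$ otherwise. Lemma 4 gives a weight $u$ that dominates the average of these weights and has mass $\mathbb E_a\dim(S\cap K_a)<\alpha\dim S$. Then $\{u\ge\alpha\}$ is a proper subspace containing all heavy vectors of $S$. Repeat until the subspace is dense.

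**The invariant.** We process the $N$ positions $p$ in turn. For a close word $c$, let $I(c)$ be the set of processed positions where $c_p=w_p$. We maintain a tame system $Z$, linear forms $x_p$ on $Z$ for all positions $p$, and a decomposition
$$Z=\bigoplus_I Z_I$$
into nonzero dense subspaces. The labels $I$ are distinct sets of processed positions. We require that every close $c$ has a heavy vector $v_c\in Z_{I(c)}$ with
$$\varphi(v_c)=1,\qquad x_p(v_c)=c_p-w_p\quad\text{for all }p.$$
By (i), $\dim Z\le L$. In particular, there are at most $L$ labels.

To start, take $\mathbb F\oplus W$ with $\varphi(t,g)=t$ and $x_p(t,g)=(t(c_0-w)+g)_p$. Let $K_a$ be the common kernel of the $x_p$ for $p$ in block $a$. This system is tame by hypothesis, and $v_c=(1,c-c_0)$ is heavy. Shrink the system by (ii). If the result is nonzero, give it the empty label.

**Processing a position $p$.** Define
$$\widehat Z=\{(y_0,\dots,y_L)\in Z^{L+1}:\ \varphi(y_t)=x_p(y_{t-1})\text{ for }1\le t\le L\}.$$
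Give it the subspaces $\widehat K_a=\widehat Z\cap K_a^{L+1}$. Define the new $\varphi$ and all the new $x_{p'}$ by applying the old forms to $y_0$.

This system is tame. Indeed, let $S\subseteq\widehat Z$ be a subspace on which $\varphi(y_0)=0$, and put
$$Y_t=\{y_t:\ y\in S,\ y_0=\dots=y_{t-1}=0\}.$$
The equations defining $\widehat Z$ show that every $Y_t$ lies in $\ker\varphi$. Filtering by the first nonzero component gives
$$\dim S=\sum_t\dim Y_t,\qquad\dim(S\cap\widehat K_a)\le\sum_t\dim(Y_t\cap K_a).$$
So tameness of $Z$ implies tameness of $\widehat Z$.

For a close $c$, put $\eta=c_p-w_p$. The vector
$$\widehat v_c=(v_c,\eta v_c,\dots,\eta^Lv_c)$$
is a heavy vector of $\widehat Z$ with the required values of all the linear forms.

For each label $I$, shrink $\widehat Z\cap Z_I^{L+1}$ to a dense subspace $D_I$. It has dimension at most $L$, and it contains $\widehat v_c$ whenever $I(c)=I$. Define two subspaces of $D_I$:

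* $D_I^0$ consists of the vectors with $y_1=\dots=y_L=0$.
* $D_I^\times$ is the largest subspace $Y\subseteq D_I$ such that every $y\in Y$ has a *predecessor* in $Y$. A predecessor of $y$ is a vector $y'$ with $(y'_1,\dots,y'_L)=(y_0,\dots,y_{L-1})$.

To compute $D_I^\times$, start with $Y=D_I$ and repeatedly pass to the subspace of vectors that have a predecessor in $Y$.

Suppose $I(c)=I$. If $\eta=0$, then $\widehat v_c\in D_I^0$. If $\eta\ne0$, then $\eta^{-1}\widehat v_c$ is a predecessor of $\widehat v_c$, so $\widehat v_c\in D_I^\times$.

Moreover, $D_I^0\cap D_I^\times=0$. Otherwise, start with a nonzero vector of the intersection and take $L$ successive predecessors. We obtain vectors whose last nonzero components are in places $0,1,\dots,L$. These are $L+1$ independent vectors in $D_I$, a contradiction.

Shrink $D_I^0$ and $D_I^\times$ by (ii), and label the results $I\cup\{p\}$ and $I$ respectively. Discard zero spaces. The sum of the remaining spaces over all $I$ is direct, because the sum of the $Z_I^{L+1}$ is direct. Restricting $\widehat Z$ to this sum restores the invariant.

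**Output.** After all positions are processed, there are at most $L$ labels. The agreement set of every close word is one of them.

A close word $c$ is the only word of $H$ that agrees with $w$ on $I(c)$. Indeed, a nonzero difference would vanish on at least a fraction $\alpha>\rho$ of the blocks, contrary to the hypothesis. So there are at most $L$ close words. To find them, solve one linear system per label and check the agreement of the solution.

After initialization, every system has dimension at most $L(L+1)$. The running time is therefore polynomial. ∎

**Proof of Theorem 1.** Compute the affine space of Proposition 8. By Lemma 7, its encoding satisfies the hypothesis of Proposition 9. That proposition bounds and finds the list. ∎

## 6. The Johnson radius

We prove Theorem 3. Notation introduced here is local to this section. Let $\mathbb F=\mathbb F_q$ and $d=k-1$. If $d=0$, test the constants occurring in $w$. Assume $d\ge1$.

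### 6.1 A curve through the product set

Choose nonnegative integers $b_1,\dots,b_m\le N^{O(1)}$ such that the sums $\sum b_i\gamma_i$, for $|\gamma|<s$, are distinct. As in [KS], take $b_i=s^i\bmod p$, where the prime $p$ divides no difference of the distinct integers $\sum\gamma_is^i$. These differences have at most $N^2(m+1)\log_2s$ prime factors in total, so a search finds such a $p\le N^{O(1)}$.

Choose distinct monic irreducible polynomials $\pi_1,\dots,\pi_m\in\mathbb F[z]$, different from $z$ and of degree $O(\log(m+1))$. If $q>m$, linear ones suffice. Otherwise use exhaustive search. Put
$$K=\mathbb F(z),\qquad\zeta_i=z^{b_i}\prod_{j\ne i}\pi_j,\qquad g_i(X)=\prod_{a\in A_i}(X-a),$$
and define
$$\mathcal O=K[T,X_1,\dots,X_m]\big/\big(g_i(X_i)-\zeta_iT:\ 1\le i\le m\big).$$
This is a free $K[T]$-module with basis $X^e$, where $0\le e_i<n$.

Let $\mathcal O_D$ be the $K$-span of those $X^eT^t$ with $0\le e_i<n$ and $|e|+nt\le D$. Rewriting $X_i^n$ by its defining relation does not increase this weighted degree. So $\mathcal O_D\mathcal O_{D'}\subseteq\mathcal O_{D+D'}$. Counting the values of $t$ for each $e$ gives
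$$\dim_K\mathcal O_D\ge n^{m-1}(D-mn).\tag{10}$$

For $a\in\mathcal A$, the root $a_i$ of $g_i$ is simple. So there is a unique series $x_{i,a}(t)\in\mathbb F[[t]]$ with $x_{i,a}(0)=a_i$ and $g_i(x_{i,a}(t))=t$. Sending $X_i$ to $x_{i,a}(\zeta_iT)$ defines a $K[T]$-algebra homomorphism $\iota_a:\mathcal O\to K[[T]]$.

**Lemma 10.**

1. *The messages map injectively into $\mathcal O_d$.*
2. *$\mathcal O$ is an integral domain.*
3. *Every nonzero $y\in\mathcal O_D$ satisfies $\sum_{a\in\mathcal A}\operatorname{ord}_T\iota_a(y)\le Dn^{m-1}$.*

*Proof.* (1) Write a message as $\sum_{|\gamma|<s}f_\gamma\prod_i g_i(X_i)^{\gamma_i}$, where each $f_\gamma\in\mathbb F[X_1,\dots,X_m]$ has individual degrees less than $n$. Its image is $\sum_\gamma f_\gamma\zeta^\gamma T^{|\gamma|}\in\mathcal O_d$. The $\zeta^\gamma$ have distinct orders at $z=0$, so they are linearly independent over $\mathbb F$. Hence the image vanishes only if every $f_\gamma$ does.

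(2) Put $T'=T\pi_1\cdots\pi_m$ and $E=K(T)=\mathbb F(T')(z)$. Let $\xi_i$ be a root of
$$h_i(X)=g_i(X)-z^{b_i}T'/\pi_i$$
in an algebraic closure of $E$. Fix $i$. Let $v$ be the $\pi_i$-adic valuation of $E$ that is trivial on $\mathbb F(T')$, and extend it to the algebraic closure.

For $j\ne i$, the polynomial $h_j$ is monic with $v$-integral coefficients. Its reduction is $g_j(X)-cT'$, where $c\ne0$ is algebraic over $\mathbb F$. This reduction is separable: we have $g_j'\ne0$, all roots of $g_j'$ are algebraic over $\mathbb F$, and $T'$ is transcendental.

Hence $v$ is unramified in $E_i=E(\xi_j:j\ne i)$, and $v(E_i^\times)=\mathbb Z$. On the other hand, $v(g_i(\xi_i))=-1$ forces $v(\xi_i)=-1/n$. Thus $[E_i(\xi_i):E_i]=n$.

This holds for every $i$, so $[E(\xi_1,\dots,\xi_m):E]=n^m$. Therefore $\mathcal O\otimes_{K[T]}E$ is a field. The free module $\mathcal O$ embeds in it.

(3) The determinant of multiplication by $y$ is a nonzero element of $K[T]$, by (2). In the basis $X^e$, the matrix entry $(e',e)$ has $T$-degree at most $(D+|e|-|e'|)/n$. So the determinant has degree at most $Dn^{m-1}$.

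The maps $\iota_a$ give all $n^m$ embeddings over $E$ of the fraction field of $\mathcal O$. The determinant is therefore the norm $\prod_a\iota_a(y)$. Compare its order at $T=0$ with its degree. ∎

### 6.2 Interpolation

Set
$$\mu=2sn^{2m}(m+3),\qquad D=mn+\big\lceil(\mu+1)\sqrt{snd}\,\big\rceil.$$
For $a\in\mathcal A$, put
$$W_a=\sum_{|\nu|<s}w_{a,\nu}\prod_i(\iota_a(X_i)-a_i)^{\nu_i}.$$
If $\mathrm{Enc}(f)_a=w_a$, Taylor's formula gives $\iota_a(f)\equiv W_a\pmod{T^s}$.

We seek a nonzero polynomial $\Psi(Y)=\sum_j\Psi_jY^j$, with $\Psi_j\in\mathcal O_{D-jd}$, satisfying the following condition. For every $a$ and every $0\le j<\mu$, the coefficient of $Y^j$ in $(\iota_a\Psi)(W_a+Y)$ is divisible by $T^{s(\mu-j)}$.

These are $n^ms\mu(\mu+1)/2$ homogeneous linear equations over $K$. By (10), the number of unknowns is at least
$$n^{m-1}\sum_{j\ge0}\max\{0,D-mn-jd\}\ \ge\ \frac{n^{m-1}(D-mn)^2}{2d}\ \ge\ \frac{n^ms(\mu+1)^2}{2}.$$
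So $\Psi$ exists. The system has size $N^{O(1)}$ and entries in $\mathbb F[z]$ of degree $N^{O(1)}$. In polynomial time, fraction-free elimination finds a nonzero solution with entries in $\mathbb F[z]$ of degree $N^{O(1)}$.

Suppose $\mathrm{Enc}(f)$ agrees with $w$ on a fraction $\beta>\sqrt R$ of the blocks. Then $sn^{2m}(\beta^2-R)$ is a positive integer, so $\beta-\sqrt R\ge1/(2sn^{2m})$. Hence
$$\mu\beta\ge\mu\sqrt R+m+3>\frac D{sn}.$$
The element $\Psi(f)\in\mathcal O_D$ has order at least $s\mu$ at every agreeing block. Its total order is at least $s\mu\beta n^m>Dn^{m-1}$. By Lemma 10(3), $\Psi(f)=0$.

### 6.3 Finding the roots

Fix $a\in\mathcal A$ and put $M=Dn^{m-1}+1$. The series $\iota_a(\Psi_j)$, and the series $\iota_a(X^e)$ for $|e|\le d$, lie in $\mathbb F[z][[T]]$. Choose a positive integer $b\le N^{O(1)}$ exceeding the $z$-degrees of their first $M$ coefficients.

Substituting $T=z^b$ is a ring homomorphism $\mathbb F[z][[T]]\to\mathbb F[[z]]$. Write $\widehat y$ for the image of $\iota_a(y)$.

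If $y$ is a nonzero message or a nonzero $\Psi_j$, Lemma 10 shows that $\iota_a(y)$ has $T$-order less than $M$. By the choice of $b$, we get $\widehat y\not\equiv0\pmod{z^{bM}}$. Consequently:

* $\widehat\Psi\in\mathbb F[[z]][Y]$ is nonzero modulo $z^{bM}$ and has $Y$-degree at most $D$;
* every desired message satisfies $\widehat\Psi(\widehat f)=0$;
* a message $f$ can be recovered from $\widehat f\bmod z^{bM}$ by linear algebra over $\mathbb F$.

Run the recursion of [RR] on $\widehat\Psi$ for $bM$ levels. At each node, divide the current polynomial by the largest power of $z$ dividing it. For each root $c\in\mathbb F$ of its reduction modulo $z$, record $c$ as the next coefficient and substitute $Y\mapsto c+zY$. Every power-series root follows one of these branches.

If $c$ has multiplicity $r$, then after the substitution the coefficient of $Y^r$ has $z$-order exactly $r$. All higher coefficients have larger order. So the next division removes at most $z^r$, and the next reduction has degree at most $r$. Each level therefore has at most $D$ nodes, and it suffices to know $\widehat\Psi$ modulo $z^{bM(D+2)}$.

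For each leaf, recover the message if there is one, and check its distance from $w$. Apart from $N^{O(1)}$ field operations, the algorithm only finds roots of $N^{O(1)}$ polynomials over $\mathbb F_q$ of degree at most $D$. This takes expected time $(N\log q)^{O(1)}$ by standard randomized root finding, or deterministic time $(Nq)^{O(1)}$ by exhaustive search. Theorem 3 follows. ∎
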